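\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\eps}{\epsilon}
\newcommand{\Stab}{{\mathrm{Stab}}}
\newcommand{\calb}{{\mathcal B}}
\newcommand{\calc}{{\mathcal C}}
\newcommand{\cald}{{\mathcal D}}
\newcommand{\calg}{{\mathcal G}}
\newcommand{\calk}{{\mathcal K}}
\newcommand{\calq}{{\mathcal Q}}
\newcommand{\calu}{{\mathcal U}}
\newcommand{\calx}{{\mathcal X}}
\newcommand{\wt}{\widetilde}

\title{On groups of finite exponent and type $FP_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We prove that for every sufficiently large odd integer $n$, every
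  countable group of exponent $n$ embeds in a simple group of exponent
  $n$ and type $FP_2$.  This is a homological version of Higman's
  embedding theorem that stays inside a Burnside variety.  In
  particular, there are continuum many infinite simple groups of
  exponent $n$ and type $FP_2$.  The proof interleaves Burnside
  relations with relations that make each earlier relator bound a
  surface.
\end{abstract}

\section{Introduction}

A group is of type $FP_2$, or almost finitely presented, if it is the
quotient of a finitely presented group by a perfect normal subgroup.
Bestvina and Brady showed that such a group need not be finitely
presented~\cite{bb}.  Leary used branched covers of their cube
complexes to build uncountably many groups of type $FP$~\cite{ufp}.
He deduced a homological analogue of Higman's embedding theorem: every
countable group embeds in a group of type $FP_2$~\cite{afp}.  Leary
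and Vankov asked when the groups of~\cite{ufp} are virtually
torsion-free or residually finite~\cite{lv}, and Vankov has recently
obtained uncountably many residually finite groups of type $FP$ in
this way~\cite{vankov}.

Here we consider the opposite extreme, and ask how much torsion a
group of type $FP_2$ can have.  Say that a group has exponent $n$ if
it satisfies the law $g^n=1$.

\begin{theorem}\label{thm:main}
  There is an integer $n_0$ such that for every odd $n\geq n_0$, every
  countable group of exponent $n$ embeds in an infinite simple group
  of exponent $n$ and type $FP_2$.
\end{theorem}

For each $n$, one finitely presented group accounts for all of these
embeddings.

\begin{theorem}\label{thm:uniform}
  For each odd $n\geq n_0$ there is a finitely presented group
  $\widehat G$ with the following property.  For every countable group
  $B$ of exponent $n$, there is a perfect normal subgroup of $\widehat
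  G$ whose quotient is an infinite simple group of exponent $n$ that
  contains $B$.
\end{theorem}

To our knowledge, no infinite group of finite exponent and type $FP_2$
has appeared in the literature.  Free Burnside groups of rank at least
two and large odd exponent are infinite~\cite{na}, but their second
homology is not finitely generated~\cite[\S31]{ol}.  Ol'shanskii and
Sapir constructed finitely presented groups that are extensions of a
non-locally finite group of finite exponent by $\zz$~\cite{os}.  An
infinite finitely presented periodic group has recently been
constructed, but its elements have unbounded
order~\cite{oaione,oaitwo}.  Bartholdi and Mikhailov have extended
Leary's embedding theorem to type $FP_k$ for each $k$~\cite{bm}.  Both
of these embedding theorems use HNN extensions, which introduce
elements of infinite order.  Without the condition $FP_2$, embeddings
into finitely generated simple groups of large odd exponent are
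known~\cite[\S35]{ol}.  We make no claim about finite presentability,
type $FP_3$ or even exponents, and we do not estimate $n_0$.

The group in Theorem~\ref{thm:uniform} is a direct limit of small
cancellation quotients.  At each stage we kill some $n$th powers,
following Delzant and Gromov~\cite{dg} and
Coulon~\cite{couone,coutwo}.  We also take one relator that has
already been imposed, find a surface that it bounds in a presentation
complex for $\widehat G$, and kill the fundamental group of that
surface.  This creates more relators, whose turn comes later.  In the
limit every relator is a product of commutators of relators.

The difficulty is to keep $n$ fixed, since this requires the surfaces
to satisfy small cancellation conditions with the same constants at
every stage.  We achieve this by writing a different element of an
infinite group $A$ on each curve of a system that fills the surface.
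Where two curves cross, two copies of $A$ have to commute, and this
takes only finitely many relations.  The resulting complexes have
virtually special fundamental groups, which gives them covers with no
short essential loops.  Passing to a cover multiplies the number of
boundary components, so we cancel covers of coprime degrees against
each other.

Several ingredients have precedents.  Commuting subgroups make
infinitely many relations redundant already in Bestvina-Brady groups,
and Brown and Leary used graphical small cancellation to construct
groups of type $FP$~\cite{bl}.  Section~\ref{sec:three} is a version
of the induction in~\cite{dg,couone,coutwo}; we include proofs because
we kill non-cyclic subgroups.  Section~\ref{sec:four} is a form of the
principle that aperiodic words survive in Burnside quotients, for
which see~\cite{na,couthree,cg}.

After some background, Sections \ref{sec:three}~and~\ref{sec:four}
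describe one stage of the induction.  Section~\ref{sec:five}
constructs the complexes that underlie our surfaces, and
Section~\ref{sec:six} constructs the initial group.  The extra
relations are found in Section~\ref{sec:seven}, and the proof is
completed in Section~\ref{sec:eight}.  Section~\ref{sec:nine} gives
two applications.

\section{Background}\label{sec:back}

We use the standard facts about $C'(1/6)$ complexes, including Dehn's
algorithm~\cite{lynsch}.  If a finite $C'(1/6)$ presentation has no
repeated relators and no proper powers, then its complex is
aspherical.  Its group is torsion-free, hyperbolic and
cubulated~\cite{wise}, hence virtually special~\cite{agol}, and hence
linear over $\zz$~\cite{hw}.

In a simply connected $C'(1/100)$ complex, call a reduced edge path
\emph{taut} if no subpath runs along more than $9/10$ of the boundary
of a 2-cell.  A reduced disc diagram that is neither a single cell nor
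a ladder has at least three shells or spurs~\cite[thm.~9.4]{mw}.
Hence two taut paths with the same ends bound a \emph{ladder}: a chain
of edges and 2-cells, with consecutive members meeting in a vertex or
a piece, and with the two paths as its two sides.  Applying this to a
geodesic and an arc of a 2-cell shows that the boundary of each 2-cell
is embedded and convex.

For hyperbolic spaces we follow~\cite{couone}.  We write $|x-y|$ for
distance, $\langle x,y\rangle_z$ for the Gromov product and
$\|g\|=\lim|g^jx-x|/j$ for stable translation length.  An isometry $g$
is loxodromic if $\|g\|>0$.  A subset $Y$ of a $\delta$-hyperbolic
length space $X$ is \emph{strongly quasiconvex} if it is
$2\delta$-quasiconvex and its path metric exceeds the metric of $X$ by
at most $8\delta$.

Given a family of such subsets, the cone-off $\dot X$ is formed by
attaching a hyperbolic cone of radius $\rho$ to each of them.  The
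open $\rho$-balls about the apices are disjoint, and their complement
is $X$.  The distance in $\dot X$ between points of $X$ is the infimum
of the costs of chains of points of $X$ joining them.  A step in a
chain costs its length in $X$.  Alternatively, a step that has length
$t$ in the path metric of some $Y$ may cross the cone at a cost
$\mu(t)\leq t$, where $t\leq\pi\sinh(\mu(t)/2)$ if $\mu(t)<2\rho$.  In
particular, for $x,y\in X$,
\begin{equation}\label{eq:distort}
  |x-y|_{\dot X}=s<2\rho\quad\Longrightarrow\quad
  s\leq|x-y|_X\leq\pi\sinh(s/2).
\end{equation}
The following is the small cancellation theorem of Delzant, Gromov and
Coulon \cite[prop.~3.15 and thm.~6.11]{couone}; see also
\cite[\S5]{coutwo} and \cite[thm.~4.12]{csw}.

\begin{theorem}\label{thm:sc}
  There are positive constants $\delta_0,\delta_1,\Delta_0,\rho_0$ as
  follows.  Let $G$ act by isometries on a $\delta$-hyperbolic length
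  space $X$ with $\delta\leq\delta_0$, and let $\rho\geq\rho_0$.  Let
  $\calq$ be a $G$-invariant family of pairs $(H,Y)$ with $Y$ strongly
  quasiconvex and $H$ normal in $\Stab(Y)$.  Suppose that for distinct
  pairs the $5\delta$-neighbourhoods of the sets $Y$ meet in a set of
  diameter at most $\Delta_0$, and that $\|h\|\geq10\pi\sinh\rho$ for
  every non-identity element $h$ of every $H$.  Let $K$ be generated
  by the groups $H$, and put $\bar G=G/K$ and $\bar X=\dot X/K$.

  Then $\bar X$ is a $\delta_1$-hyperbolic length space, and the image
  of the apex over $Y$ has stabilizer $\Stab(Y)/H$.  The group $K$
  acts freely on $X$, and for $x\in X$ the ball $B(x,\rho/20)$ of
  $\dot X$ maps isometrically onto $B(\bar x,\rho/20)$.
\end{theorem}

We may assume that $\delta_1\geq1$.  From now on a \emph{hyperbolic
space} is a $\delta_1$-hyperbolic length space, and a \emph{segment}
$[x,y]$ is a path from $x$ to $y$ of length at most $|x-y|+\delta_1$.
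Fix $\eps\geq100\delta_1$ so large that the following standard facts
hold in every hyperbolic space~\cite{cdp,couone,coutwo}.

\begin{itemize}
\item[(H1)] The distance from $z$ to $[x,y]$ is within $\eps$ of
  $\langle x,y\rangle_z$.  If corresponding ends of two segments are
  at most $d$ apart, then the segments are $\eps$-close except within
  $d+\eps$ of their ends.  A segment lies within $\eps(1+\log l)$ of
  any path with the same ends and length at most $l$, where $l\geq1$.

\item[(H2)] An isometry that moves $x$ and $y$ by at most $d$ moves
  each point of $[x,y]$ by at most $d+\eps$.  Except within $2d+\eps$
  of the ends, it agrees to within $\eps$ with a translation along
  $[x,y]$.

\item[(H3)] Suppose that $\langle x_{j-1},x_{j+1}\rangle_{x_j}\leq a$
  for $0<j<k$, and that $|x_j-x_{j+1}|\geq10(a+\eps)$ for $0<j<k-1$.
  Then $\langle x_0,x_k\rangle_{x_j}\leq a+\eps$ for all $j$, and
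  $|x_0-x_k|\geq\sum_j|x_j-x_{j+1}|-2k(a+\eps)$.

\item[(H4)] A loxodromic $g$ has a strongly quasiconvex
  \emph{cylinder} $Y_g$, which depends only on its pair of fixed
  points at infinity.  It is at Hausdorff distance at most $\eps$ from
  a line $\rr\rightarrow X$ that changes distances by at most $\eps$.
  An isometry $h$ that fixes both ends agrees on this line, to within
  $\eps$, with translation by $\pm\|h\|$.  If $\|g\|\geq\eps$ then
  $|gx-x|\geq2d(x,Y_g)-\eps$ for all $x$.

\item[(H5)] For every isometry $g$ and every $J$ there is a point $x$
  with $|g^jx-x|\leq j\|g\|+\eps$ for $0\leq j\leq J$.

\item[(H6)] The open $(a+\eps)$-neighbourhood of an $a$-quasiconvex
  set is strongly quasiconvex.  Define the \emph{overlap} of two sets
  to be the diameter of the intersection of their
  $\eps$-neighbourhoods.  If each set is a segment or is strongly
  quasiconvex, then the diameter of the intersection of their
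  $a$-neighbourhoods exceeds their overlap by at most $2a+\eps$.
\end{itemize}

We write $E(g)$ for the stabilizer of $Y_g$, and we fix three more
absolute constants:
\[D=\pi\sinh(1000\eps),\qquad \rho=\max\{\rho_0,10^6D\},\qquad
\eta=\min\{\Delta_0,10^{-3}/\rho\}.\]

\section{Small cancellation quotients}\label{sec:three}

Throughout, $n$ is odd.  None of the constants in this section or the
next depends on $n$.

\begin{definition}
  An action of $G$ on a hyperbolic space is \emph{$M$-good} if
  \begin{itemize}
  \item[\rm(G1)] $g^n=1$ whenever $\|g\|<1/M$;
  \item[\rm(G2)] whenever $|x-y|\geq M$, any two elements that move
    both $x$ and $y$ by at most $100\eps$ generate a torsion-free
    cyclic group.
  \end{itemize}
\end{definition}

\begin{lemma}\label{lem:good}
  For an $M$-good action the following hold.
  \begin{itemize}
  \item[\rm(a)] If $g$ is loxodromic then $E(g)$ is infinite cyclic.
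  \item[\rm(b)] If $g,h$ move $x,y$ by at most $d$ and $|x-y|\geq
    M+100(d+\eps)$, then $\langle g,h\rangle$ is torsion-free and
    cyclic.
  \item[\rm(c)] If a loxodromic $g$ moves $x$ by at most $d$, then
    $d(x,Y_g)\leq10d+C$, where $C$ depends only on $M$.
  \end{itemize}
\end{lemma}

\begin{proof}
  (a) An element that exchanges the ends of $Y_g$ is not loxodromic,
  so it has odd order by (G1), which is absurd.  Thus signed
  translation length defines a homogeneous quasimorphism $\beta$ on
  $E(g)$, of defect at most $4\eps$.  Let $E_0$ be the set on which
  $|\beta|\leq50\eps$; it contains all commutators.  By (G2) and (G1),
  any two elements of $E_0$ lie in a cyclic group on which $\beta$ is
  injective.  Since $\beta$ is invariant under conjugation, $E_0$ is
  central.  If $1\neq u\in E_0$ then $E(g)=\langle u\rangle E_0$.  So
  $E(g)$ is abelian whether or not $E_0$ is trivial.  Hence $\beta$ is
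  an injective homomorphism, and its image is discrete by (G1).

  (b) Put $u=[g,h]$.  By (H2), the elements $u$, $gug^{-1}$ and
  $huh^{-1}$ move the middle of $[x,y]$ by at most $100\eps$.  If
  $u\neq1$, then (G2) shows that $u$ is loxodromic and that $g,h\in
  E(u)$, contradicting (a).  So $g$ and $h$ commute.  We may assume
  that $g\neq1$.  If $g$ translates the middle of $[x,y]$ by at most
  $50\eps$ it is loxodromic by (G2) and (G1), and otherwise it is
  loxodromic by (H3).  Now $h\in E(g)$.

  (c) Let $y\in Y_g$ be almost closest to $x$.  It is moved by at most
  $d+4\eps$.  Assume that $|x-y|\geq10(d+5\eps)$, and let $z\in[x,y]$
  be at distance $3(d+5\eps)$ from $x$.  Since $g$ preserves distance
  to $Y_g$, (H2) gives an absolute bound for $|gz-z|$.  Apply (H4) to
  $g^k$ and $z$, where $k=\lceil\eps M\rceil$.
\end{proof}

Say that a $G$-invariant family of pairs $(H,Y)$, with each $Y$
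strongly quasiconvex, is \emph{$L$-admissible} if the following hold.
Each pair either has the form $(E(w)^n,Y_w)$ or has $H=\Stab(Y)$.  The
sets in distinct pairs have overlap at most $\eta L$.  Each
non-identity element of each $H$ has $\|h\|\geq10\pi L\sinh\rho$.  For
large $L$, Theorem~\ref{thm:sc} applies to such a family once the
metric has been divided by $L$, and $\dot X$, $\bar X$, $\bar G$ will
refer to this construction.

\begin{proposition}\label{prop:step}
  Given an $M$-good action and an $L$-admissible family, with $L$
  sufficiently large in terms of $M$, the following hold.
  \begin{itemize}
  \item[\rm(a)] If $\bar g^n\neq1$ and $\|\bar g\|\leq1/J$ for a
    positive integer $J$, then $\bar g$ has a loxodromic preimage $g$
    with $\|g\|\leq DL/J$.
  \item[\rm(b)] The map $X\rightarrow\bar X$ is $(1/L)$-Lipschitz and
    is injective on sets of diameter at most $L$.  It induces
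    isomorphisms of point stabilizers.  If $g\neq1$ fixes a point of
    $X$, then every fixed point of $\bar g$ in the image of $X$ is the
    image of a fixed point of $g$.
  \item[\rm(c)] The action of $\bar G$ on $\bar X$ satisfies {\rm(G2)}
    with constant $10\rho$.
  \end{itemize}
\end{proposition}

\begin{proof}
  In this proof distances in $X$ are divided by $L$.  Let $x\in X$.
  By Theorem~\ref{thm:sc}, an element $\bar g$ that moves $\bar x$ by
  at most $\rho/100$ has a unique preimage that moves $x$ by at most
  $\rho/100$ in $\dot X$.  Call this its \emph{lift} at $x$.  If $\bar
  g,\ldots,\bar g^J$ all have lifts at $x$, these are $g,\ldots,g^J$.
  Distinct apices are at least $2\rho$ apart, so an element that moves
  by at most $d$ a point lying more than $d$ inside a cone fixes its
  apex.  Together with (H5) this gives:
  \begin{itemize}
  \item[($*$)] if $\|\bar g\|\leq1/J$, then either $\bar g$ fixes an
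    apex, or there is $x\in X$ such that $\bar g,\ldots,\bar g^J$ all
    move $\bar x$ by at most $8\eps$.
  \end{itemize}
  In the first case $\bar g^n=1$.  In the second, the lift satisfies
  $|g^Jx-x|_X\leq D$ by~\eqref{eq:distort}.  This and (G1) prove (a).

  Next let $x\in X$, and suppose that $\bar g,\bar h$ move each point
  of a segment $[\bar x,\bar z]$ of length $\rho/50$ by at most
  $d=101\eps$.  Let $g,h$ be their lifts at $x$ and let $z$ be the
  preimage of $\bar z$ near $x$.  There are two possibilities.
  \begin{itemize}
  \item[($\alpha$)] The point $z$ lies more than $d$ inside a cone,
    and $g,h$ fix its apex.
  \item[($\beta$)] There is $x'\in X$ within $2d$ of $z$, and
    by~\eqref{eq:distort} the elements $g,h$ move $x$ and $x'$ by at
    most $D$ in $X$.
  \end{itemize}
  In both cases $\langle g,h\rangle$ is torsion-free and $\langle\bar
  g,\bar h\rangle$ is cyclic.  In case ($\alpha$) this follows from
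  the form of the pairs $(H,Y)$.  In case ($\beta$) it follows from
  Lemma~\ref{lem:good}(b), since $|x-x'|_X\geq\rho/100\geq10^4D$.

  Only the last claim of (b) is not immediate.  If $g\neq1$ fixes $x$,
  then it has finite order.  By the previous paragraph each fixed
  point of $\bar g$ lies within $\rho/50$ of $\bar x$, and so it lifts
  to a fixed point of $g$.

  For (c), note that a segment of length $10\rho$ contains a segment
  of length $\rho/50$ that starts in the image of $X$.  So the group
  in (G2) is cyclic, and it is torsion-free provided that each of the
  two given elements is trivial or has infinite order.  Suppose then
  that $\bar g\neq1$ has finite order and moves by at most $100\eps$
  two points that are at least $10\rho$ apart.  Let $\bar p$ be the
  apex or point given by ($*$), with $J$ the order of $\bar g$.  There
  is a segment $\sigma$ of length at least $5\rho$ starting at $\bar
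  p$ whose points are moved by at most $101\eps$.  If $\bar p$ is not
  an apex, then the lift of $\bar g$ there has finite order, which we
  have seen to be impossible.

  If $\bar p$ is an apex, let $\bar x$ be the first point of $\sigma$
  in the image of $X$, and let $g$ be the lift at $x$.  Looking back
  along $\sigma$ we are in case ($\alpha$), so $g$ fixes an apex $v$
  over $\bar p$.  Since $\bar g\neq1$, the base of this cone is $Y_g$,
  and $g$ fixes no other apex.  Looking forward along $\sigma$ we are
  therefore in case ($\beta$).  The point $x'$ is at least
  $\rho+\rho/100$ from $v$, and so at least $\rho/100$ from $Y_g$.
  For large $L$ this contradicts Lemma~\ref{lem:good}(c).
\end{proof}

We always take $L\geq10\rho$.  Let $\calb$ be the family of pairs
$(E(w)^n,Y_w)$ with $0<\|w\|\leq\eta L/1000$, and let
$M_0=\max\{10\rho,\lceil1000D/\eta\rceil\}$.

\begin{corollary}\label{cor:burnside}
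  For an $M$-good action, if $L$ is sufficiently large in terms of $M$
  and $n\geq10\pi ML\sinh\rho$, then $\calb$ is $L$-admissible.  The
  quotient by any $L$-admissible family that contains $\calb$ is
  $M_0$-good.
\end{corollary}

\begin{proof}
  By Lemma~\ref{lem:good}(b), distinct cylinders in $\calb$ have
  overlap at most $M+100(\eta L/1000+7\eps)\leq\eta L$.  By (G1),
  non-identity elements of $E(w)^n$ have translation length at least
  $n/M$.  Now apply Proposition~\ref{prop:step} with
  $J=\lceil1000D/\eta\rceil$.
\end{proof}

For $M\geq M_0$ this can be repeated with the same $L$ and $n$.
Translation lengths tend to zero, so by (G1) the direct limit has
exponent $n$.  We shall start the induction from trees.

\begin{lemma}\label{lem:tree}
  For each $P\geq1$ there are integers $\ell(P)\geq1000P$ and $M(P)$
  as follows.  Let $G$ act without inversions on a tree $T$, with
  vertex stabilizers of exponent $n$, so that only the identity fixes
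  a path of length three.  Let $K$ be generated by a
  conjugation-invariant set of elements, each of which has translation
  length at least $\ell(P)$ and generates the stabilizer of its axis.
  Suppose that distinct axes share at most $P$ edges.

  Then Proposition~\ref{prop:step} applies to the family of axes and
  gives an $M(P)$-good action on a space $\bar X\supseteq T/K$ in
  which edges have length at most~$1$.  Filling the images of the axes
  makes $T/K$ into a simply connected $C'(1/100)$ complex.  If all the
  given translation lengths equal $m$, then $T/K\rightarrow\bar X$ is
  a quasi-isometry, with constants depending only on $P$ and $m$.
\end{lemma}

\begin{proof}
  Give the edges length $1000\eps$.  The action is then $M$-good for
  $M=10^4\eps$, since the elements considered in (G2) fix a path of
  length three.  Choose $L$ large in terms of $P$, and then $\ell(P)$
  so that the family is $L$-admissible.  Proposition~\ref{prop:step}
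  with $J>DLM$ shows that the quotient is good.  The claim about the
  2-complex holds because $K$ acts freely on $T$.  For the last claim,
  a step across a cone that costs less than $1$ is controlled by the
  inequality for $\mu$, and any other such step can be replaced by a
  path of at most $m$ edges in $T/K$.
\end{proof}

\section{Marked paths}\label{sec:four}

Fix a positive integer $m$ and a graph $\Theta$, which need not be
connected.  Suppose that some geodesics of $\Theta$ are \emph{marked},
and that this set is closed under subpaths and reversal.  Let
$\wt\Theta\rightarrow\Theta$ be a regular covering with group $G$, and
let $f$ be an equivariant map from the vertices of $\wt\Theta$ to a
hyperbolic space $X$.  Lifts of marked paths are also called marked.
The \emph{span} of a path is the distance between the images of its
ends, and its overlap with a set is the overlap of a segment joining
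those images.

\begin{definition}
  The map $f$ is \emph{$M$-tame} if the following hold.
  \begin{itemize}
  \item[\rm(T1)] Adjacent vertices have images at most $M$ apart, and
    $\langle f(p),f(q)\rangle_{f(z)}\leq M$ whenever $z$ lies on a
    marked path from $p$ to $q$.
  \item[\rm(T2)] Marked paths of bounded span have bounded length.
  \item[\rm(T3)] If corresponding ends of two marked paths have images
    at most $d$ apart, and one has span at least $10d+M$, then the two
    paths come within $2m$ of each other in $\wt\Theta$.
  \end{itemize}
\end{definition}

We write $C,C_1,C_2,\ldots$ for constants that depend only on $M$ and
$m$.  By (T1), the image of a marked path follows a segment, with
bounded deviation and bounded backtracking.  So (T3) implies that two
marked paths whose overlap exceeds some $C$ come within $2m$ of each
other.

\begin{lemma}\label{lem:aperiodic}
  If $f$ is $M$-tame, then the overlap of a marked path with a
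  cylinder $Y_w$ is at most $\|w\|+C$.
\end{lemma}

\begin{proof}
  Suppose that $\gamma$ has a longer overlap.  Take a subpath
  $\gamma_1$ of span about $C_1$ at the start of the overlap.  Take a
  power $w^k$ that translates along the overlap by between $C_2$ and
  $C_2+\|w\|$, where $C_2$ is much larger than $C_1+2mM$.  Then
  $w^k\gamma_1$ has a long overlap with a subpath $\gamma_2$ that lies
  more than $2m$ edges beyond $\gamma_1$.  By (T3) the projections of
  $\gamma_1$ and $\gamma_2$ come within $2m$ of each other in
  $\Theta$.  But $\gamma$ projects to a geodesic.
\end{proof}

\begin{proposition}\label{prop:survive}
  Suppose that $f$ is $M$-tame and that $L$ is sufficiently large in
  terms of $M$.  If every marked path has overlap at most $\eta L$
  with every set $Y$ in an $L$-admissible family, then the induced map
  from $\wt\Theta/K$ to $\bar X$ is $M_0$-tame.
\end{proposition}

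\begin{proof}
  Again we divide distances in $X$ by $L$.  Let $z$ lie on a marked
  path from $p$ to $q$, and suppose that $s=|f(p)-f(q)|_{\dot
  X}\leq\rho/10$.  We claim that $\langle
  f(p),f(q)\rangle_{f(z)}\leq5$ in $\dot X$.

  A chain of cost at most $s+1$ gives a path $\alpha$ in $\dot X$ from
  $f(p)$ to $f(q)$ of length at most $s+2$.  Replace its steps across
  cones by short paths in the bases of those cones.  This gives a path
  in $X$ whose length is bounded in terms of $\rho$.  By (H1), for
  large $L$ a segment $\sigma=[f(p),f(q)]$ of $X$ lies within $\eta$
  of this path.  At most $\rho$ of the replaced steps have length more
  than $1$, since each of these costs at least $1/2$.  By (H6), the
  part of $\sigma$ within $\eta$ of any one of them has diameter at
  most $10\eta$.  As $10\eta\rho\leq1/100$, each point of $\sigma$ is
  within $1$ of an end of $\sigma$ or of a point that lies in none of
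  these parts.  Such a point is within $2$ of $\alpha$, and $f(z)$ is
  within $1$ of $\sigma$.  The claim follows.

  Adjacent vertices now have images at most $1$ apart.  So a marked
  path whose image in $\bar X$ stays within $\rho/30$ of its initial
  point lifts into a ball on which $\dot X\rightarrow\bar X$ is an
  isometry, and the claim applies to it.  Cut an arbitrary marked path
  each time that its image first reaches distance $\rho/100$ from the
  previous cut.  The claim applies to any two consecutive portions.
  Now (H3) gives (T1) with constant $3\eps$, and bounds the number of
  portions in terms of the span.  Each portion has bounded span in $X$
  by~\eqref{eq:distort}, and so has bounded length.  This gives (T2).

  Given two paths as in (T3), use (H1) to pass to subpaths whose spans
  lie between $\rho/100$ and $\rho/50$ and whose corresponding ends
  have images at most $100\eps$ apart.  Lift both into the same ball
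  of $\dot X$.  In $X$ the lifts have span at least $\rho/100$, and
  their corresponding ends have images at most $D$ apart.  Hence (T3)
  for $f$ applies to them.
\end{proof}

\section{Tiled complexes}\label{sec:five}

Put $\ell=\ell(4)$, $b=18\ell+28$ and $P=40b$.  Choose a multiple $t$
of four such that $m=2tb\geq\ell(P)$.  Let $\Gamma$ be the following
directed graph.  It has $2t$ \emph{hubs} in cyclic order.  Successive
hubs are joined alternately by one directed \emph{arc} of length $b$
and by $q$ parallel directed arcs of length $b$, where $q$ is a large
even integer.  Let $\nu\leq mq$ be the number of vertices, and fix a
hub $o$.  A \emph{circuit} is a directed loop of length $m$.  Circuits
correspond to words of length $t$ in an alphabet $\Sigma$ of size $q$.

\begin{lemma}\label{lem:code}
  For large $q$ there are disjoint sets of circuits $\calc$ and
  $\calc_v$, for $v$ a vertex of $\Gamma$, such that:
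  \begin{itemize}
  \item[\rm(a)] every directed path of length at most $2b$ lies in a
    member of $\calc$;
  \item[\rm(b)] $\calc$ generates $H_1(\Gamma;\zz)$;
  \item[\rm(c)] $\calc_v$ consists of $2\nu+2$ circuits through $v$;
  \item[\rm(d)] no two of these circuits share a path of length $P$.
  \end{itemize}
\end{lemma}

\begin{proof}
  Each word will be obtained from its own word of period four by
  changing at most two letters.  Two such words cannot agree in twenty
  consecutive places, which gives (d).  Partition the set
  $\Sigma^2\times\Sigma^2$ of periodic words into $q^4/4$ rectangles
  $\{\alpha,\alpha'\}\times\{\beta,\beta'\}$.  The alternating sum of
  the four circuits in a rectangle is zero.  By changing one letter in
  each of two of them, we can make this sum equal to the difference of
  any two parallel arcs.  These differences and any one circuit
  generate $H_1(\Gamma;\zz)$, so $tq^2$ rectangles suffice for (b).
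  Conditions (a) and (c) need only $O(q^2)$ further words.
\end{proof}

Take a finite family of directed loops in $\Gamma$, called
\emph{positive faces}.  For each edge $e$ of $\Gamma$, choose a
perfect matching on the set of passes of these loops along $e$.
Identifying matched passes gives a graph that maps to $\Gamma$.  At
each of its vertices the corners of the positive faces form a cycle,
in which incoming and outgoing edges alternate.  The length of this
cycle is the valence.  A \emph{negative face} is a closed directed
path that follows a positive face round each corner, and changes to
the other positive pass in the middle of each edge.  Thus each
positive corner has a negative \emph{twin} with the same two edges.
Attach a 2-cell along every face.

\begin{definition}
  The resulting complex is \emph{tiled} if every vertex has valence at
  least $2\ell$ and every face reads a member of $\calc$, except for
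  some positive faces of length more than $60m$ called \emph{holes}.
  A \emph{sheet} is a connected tiled complex with no essential loop
  of length at most $30m$.
\end{definition}

In a tiled complex each edge can be continued round a corner in two
ways at each end.  The four passes along the edge realize the four
combinations.  So pieces have length at most two, and identifying all
vertices gives a $C'(1/6)$ presentation without proper powers.  The
signed sum of the faces is a non-zero 2-cycle, so the fundamental
group is non-trivial, as well as torsion-free and linear over $\zz$.
By Dehn's algorithm, a sheet has girth at least five, and every loop
in it of length at most $30m$ can be contracted without using a hole.

We need a switching argument of the kind used by Erd\H os and
Sachs~\cite{es}.

\begin{lemma}\label{lem:pack}
  Let $\Xi$ and $\Xi'$ be finite graphs, and let $U$ be a set of
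  vertices of $\Xi$ of the same size as the vertex set of $\Xi'$.  If
  $U$ is sufficiently large in terms of $b$ and the maximal valences,
  then the vertices of $\Xi'$ can be identified with $U$ so that no
  cycle of length at most $b$ uses edges of both graphs.
\end{lemma}

\begin{proof}
  Call a cycle that uses both graphs mixed.  Given an identification,
  suppose that the shortest mixed cycles have length $j\leq b$, and
  that one of them changes graph at $u$.  Choose $u'\in U$ at distance
  more than $b$ from $u$, and exchange the vertices of $\Xi'$ attached
  at $u$ and $u'$.  Consider a mixed cycle of length at most $j$ after
  the exchange.  If it met both $u$ and $u'$, then an arc of it
  between them would previously have been either a short path from $u$
  to $u'$ or a shorter mixed cycle.  If it meets just one of them,
  then it does not change graph there, since otherwise it would
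  previously have joined $u$ to $u'$.  So it was a mixed cycle before
  the exchange, and is not the one that we chose.  Repeat.
\end{proof}

\begin{proposition}\label{prop:sheets}
  Let $r$ be a directed loop in $\Gamma$ of length $km$, with $k>60$
  odd, and let $N>30m$.  There are finitely many sheets whose numbers
  of holes are at least two and have greatest common divisor one, such
  that every hole reads $r$, distinct holes are at least $N$ apart,
  and every essential loop has length at least $N$.
\end{proposition}

\begin{proof}
  The first four steps construct a tiled complex $Z_0$ with one hole,
  whose lifts to the universal cover are at least $N$ apart.

  \emph{Step 1: a collar for the hole.}  Let $W$ be the Coxeter group
  with generators $s_i$ for $i\in\zz/m\zz$, and relators $s_i^2$,
  $(s_is_{i+1})^2$ and $(s_{i-1}s_{i+1})^\ell$.  Form a complex whose
  vertices are the left cosets of the subgroups $\langle
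  s_{i-1},s_i,s_{i+1}\rangle$ and whose edges are the left cosets of
  the subgroups $\langle s_i,s_{i+1}\rangle$.  For each $w\in W$,
  attach an $m$-gon of sign $(-1)^{|w|}$ along the cosets that contain
  $w$.  This has the local structure described above, with every
  valence equal to $2\ell$.

  For $w\neq1$, the non-empty set $J=\{i:|ws_i|<|w|\}$ generates a
  finite subgroup, and so lies among three consecutive indices.
  Moreover $w$ is the unique shortest element of $w\langle s_i:i\in
  I\rangle$ exactly when $I\cap J=\emptyset$~\cite[ch.~4]{davis}.
  Hence the face $w$ meets the union of the other faces $w'$ with
  $|w'|\leq|w|$ in a path of length at most four, and this path lies
  in faces with $|w'|<|w|$.  So the complement of the open face $1$
  deformation retracts to the boundary of that face.  Take its
  $k$-fold cyclic cover and fill the lifted boundary with a positive
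  face, the hole.  Call the result $\calu$.  Map the boundary of the
  hole to $r$.  Using Lemma~\ref{lem:code}(a), extend this one face at
  a time, so that every other face reads a member of $\calc$.

  Let $\cald\subset\calu$ be the union of the faces that lie over a
  large ball in $W$.  It is finite and contractible, and we may assume
  that it contains every face within $N$ of the hole.  Call its edges
  \emph{old}.  A face outside $\cald$ has at most four old edges.

  \emph{Step 2: most of the matchings.}  Call the middle $18\ell+8$
  edges of each arc of $\Gamma$ its \emph{zone}, so that successive
  zones are twenty edges apart.  Start with the positive faces of
  $\calu$ that contain an old edge, and match two passes when they
  give the same old edge.  Record the matched pairs as the edges of a
  graph $\Xi$ whose vertices are the positive faces.  All passes of
  the hole are already matched, and any other face passes at most once
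  along each edge of $\Gamma$.  So Lemma~\ref{lem:pack} lets us
  complete a matching, on a sufficiently large even set of passes, so
  that no new edge of $\Xi$ lies on a cycle of length at most $b$.
  All completions below are of this kind.

  By Lemma~\ref{lem:code}(b), we may add members of $\calc$ as
  positive faces so that the number of passes along each arc is a
  large multiple of $2\ell$.  Call the faces now present \emph{early},
  and complete the matchings on their passes in all the zones.  Next
  add $2\ell j$ \emph{late} copies of each member of $\calc$, where
  $j$ is very large.  Join an extra vertex of $\Xi$ to every early
  face, and then complete all the matchings outside the zones.  It
  remains to match the late passes in the zones.

  \emph{Step 3: the negative faces.}  The negative faces are now
  determined except for gaps where they cross zones along late passes.
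  Call the maximal determined portions \emph{fragments}.  Suppose that
  a fragment crosses two successive zones.  Any maximal run of edges
  between them that are not old gives a short path in $\Xi$ between
  early faces, and the extra vertex rules this out.  So all twenty
  edges are old, and the fragment is a face of $\cald$.  Every other
  fragment either crosses just one zone, and so has length at most
  $2b$, or consists of the twenty edges around a hub.  Call the last
  kind \emph{short}.  The number of fragments that are not short is
  independent of $j$.

  By Lemma~\ref{lem:code}(b), for large $j$ the sum of the positive
  faces in $H_1(\Gamma;\zz)$ is also the sum of a family of members of
  $\calc$ in which each member occurs many times.  These will be the
  negative faces.  Place each fragment that is not short on its own
  member of this family, using Lemma~\ref{lem:code}(a).  Each directed
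  path of twenty edges centred at a hub is determined by one of its
  edges.  So it occurs equally often in the positive and the negative
  family, and we can place the short fragments bijectively on the
  remaining occurrences.  The gaps that are left prescribe, for each
  zone, a permutation $\pi$ of its late passes.

  The product of the signs of these permutations is $+1$.  Indeed, the
  permutation of the corners over $o$ given by following the positive
  faces once round $\Gamma$ is a $k$-cycle, which is even.  For the
  negative faces it is to be the identity.  The two differ by the
  permutations $\pi$ and the existing matchings.  The latter
  contribute an even permutation, because each arc has an even number
  of edges inside its zone and an even number outside.  Exchanging the
  places of two short fragments with the same image in $\Gamma$
  changes the signs for the two adjacent zones.  Since $\Gamma$ is
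  connected, we can make every $\pi$ even.

  \emph{Step 4: the remaining matchings.}  Regard perfect matchings as
  involutions.  An even involution of a set of even size, or the
  identity, is a product of two perfect matchings.  Write
  $\pi=\iota_1\iota_2$ with $\iota_1^2=\iota_2^2=1$.  If both factors
  are odd, split off one transposition from each, so that
  $\iota_1=\iota_1'\theta_1$ and $\iota_2=\theta_2\iota_2'$.  Then
  $\pi=\iota_1'(\theta_1\theta)(\theta\theta_2)\iota_2'$, where
  $\theta$ is a transposition disjoint from $\theta_1$ and $\theta_2$.
  In either case $\pi$ is a product of eight perfect matchings.

  Put these on eight edges of the zone, leaving nine runs of $2\ell$
  edges before, between and after them.  On each run, alternate two
  perfect matchings $\sigma,\sigma'$ whose union consists of cycles of
  length $2\ell$.  Since $(\sigma\sigma')^\ell=1$, the product along
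  the zone is $\pi$.  Position each such pair on the late passes using
  Lemma~\ref{lem:pack}.

  A vertex of the resulting complex is a cycle that alternates between
  the matchings on incoming and outgoing edges.  If all its edges are
  old, or all lie in one run, then it has length $2\ell$.  Otherwise
  its most recently added edge was placed by Lemma~\ref{lem:pack}, and
  so it has length more than $b$.  Thus the complex is tiled.  Let
  $Z_0$ be the component that contains the hole.  The map
  $\cald\rightarrow Z_0$ lifts to the universal cover, and it is
  bijective on the links of vertices within $N$ of the hole.  So no
  other lift of the hole comes within $N$ of this one.

  \emph{Step 5: covers.}  Choose a non-empty finite set of
  non-identity elements of $\pi_1(Z_0)$ that represents, up to
  conjugacy, all essential loops shorter than $N$.  Let $p\neq p'$ be
  primes.  Reducing a faithful integral representation modulo a high
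  power of $p'$ gives a finite quotient in which each of these
  elements has order divisible by $p'$.  The preimage of a Sylow
  $p$-subgroup contains none of their conjugates.  The corresponding
  cover is a sheet with the required metric properties, and its number
  of holes is at least two and prime to $p$.  Finitely many choices of
  $p$ give greatest common divisor one.
\end{proof}

\section{A graph of groups}\label{sec:six}

Fix a large odd $n$, a countable group $B$ of exponent $n$, and an
infinite 2-generator group $A$ of exponent $n$~\cite{na}.  Take
countably infinitely many copies of every sheet, and let $\Theta$ be
the disjoint union of their 1-skeleta.  For each vertex $x$ of
$\Theta$ choose a \emph{label} $a_x\in A$, so that the elements
$a_x^{\pm1}$ are all distinct and infinitely many elements of $A$
remain unused.

Each sheet determines a surface.  At a vertex $x$, assign
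\emph{sides} $0$ and $1$ alternately to the positive corners, and give
each negative corner the side opposite to that of its twin.  Take the
disjoint union of the faces, and join twin corners at $x$ by a
\emph{rung} labelled $a_x$, directed from side $0$ to side $1$.
Consider an edge from $y$ to $x$ that lies over the edge $e$ of
$\Gamma$.  Its four passes realize the four pairs of sides at its two
ends.  With four rungs they therefore form an octagon that reads
\begin{equation}\label{eq:octagon}
  (e\,a_x\,e^{-1})\,a_y\,(e\,a_x^{-1}e^{-1})\,a_y^{-1}.
\end{equation}
Fill each octagon with a 2-cell, oriented so that it runs backwards
along the positive passes.  Each rung lies on two octagons, which
traverse it in opposite directions.  So we obtain a closed oriented
surface, whose fundamental cycle is the signed sum of the faces plus
the sum of the octagons.

The octagons at $x$ form an annulus.  Each of its boundary circles
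crosses one rung for each neighbour of $x$.  If these neighbours are
$y_1,\ldots,y_j$ in cyclic order, the rungs spell a word
\[w_x=a_{y_1}^{\pm1}\cdots a_{y_j}^{\pm1}.\]
For each vertex $v$ of $\Gamma$ let $A_v$ be a copy of $A$.  In $w_x$
we regard $a_y$ as an element of $A_v$, where $v$ is the image of $y$.
Thus $w_x$ is a cyclically reduced word in the free product of the
$A_v$.

If a group $R$ contains the groups $A_v$, its \emph{coset graph} joins
each $g\in R$ to each coset $gA_v$.  If $w_x=1$ in $R$, then a
\emph{wheel of type $x$} is a translate of the closed path in this
graph that spells $w_x$.

\begin{lemma}\label{lem:R}
  There is a group $R$ of exponent $n$ that contains $B$ and is
  generated by subgroups $A_v$, in which every $w_x$ is trivial, such
  that:
  \begin{itemize}
  \item[\rm(a)] no non-identity element fixes two of the cosets
    $gA_v$;
  \item[\rm(b)] each wheel is embedded, and two cosets on a wheel
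    intersect only if they are consecutive;
  \item[\rm(c)] two wheels that meet either coincide and have the same
    type, or meet in a path of length at most four.
  \end{itemize}
\end{lemma}

\begin{proof}
  Let the free product of $B$ and the $A_v$ act on the tree whose
  vertices are its elements and the cosets of its factors.  As
  relators take the $w_x$, and a word $\beta u_\beta$ for each
  $1\neq\beta\in B$.  Here $u_\beta$ is a product of $2\ell$ letters
  taken alternately from two of the $A_v$, and these letters and their
  inverses are used nowhere else.  Since $\Theta$ has girth at least
  five, two consecutive letters determine a relator and a position in
  it.  So each relator generates the stabilizer of its axis, distinct
  axes share at most four edges, and Lemma~\ref{lem:tree} applies with
  $P=4$.  Then apply Corollary~\ref{cor:burnside} repeatedly, and let
  $R$ be the direct limit.

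  By Proposition~\ref{prop:step}(b), the factors embed in $R$ and (a)
  holds.  After the first quotient, (b) and (c) hold because the
  boundaries of 2-cells are embedded and convex.  They concern only
  the 2-neighbourhood of a pair of wheels that meet, which has
  diameter at most $5\rho$ in the first quotient space.  By
  Proposition~\ref{prop:step}(b) such a set maps injectively at every
  later stage.
\end{proof}

Define a graph of groups $\calg$ on $\Gamma$ with vertex groups
$V_v=A\times R$.  For an edge joining $u$ and $v$, identify $A\times
A_v\leq V_u$ with $A\times A_u\leq V_v$ by exchanging the two factors.
Let $T$ be the Bass-Serre tree.  By Lemma~\ref{lem:R}(a), an element
that fixes two edges at a vertex lies in the factor $A\times1$ of its
stabilizer.  These factors at the two ends of an edge intersect
trivially.  So only the identity fixes a path of length three.

A \emph{frame} at $v$ is an element $g$ of the fundamental groupoid of
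$\calg$ that leads from $o$ to $v$.  The vertices of $T$ over $v$ are
the cosets $gV_v$.  Following $g$ by the edge paths of $\Gamma$ sweeps
out a \emph{standard subtree}, a copy of the universal cover of
$\Gamma$.  Suppose that $g,g'$ are frames for the same vertex of $T$
and that their standard subtrees share a path of length three through
that vertex.  Then $g'g^{-1}$ fixes this path, and so $g=g'$.

Read the label of a rung over $v$ in $A\times1\leq V_v$.  Then the
word~\eqref{eq:octagon} is trivial in the fundamental groupoid.  So
the labels define a regular covering, with group $\pi_1(\calg)$, of
the union of all the octagons.  Its vertices are the pairs consisting
of a corner and a frame.  Since $w_x=1$ in $R$, the annuli lift
homeomorphically.  The lifted annuli and octagons are the vertices and
edges of a regular covering $\widehat\Theta$ of $\Theta$.  Sending the
annulus that contains a corner with frame $g$ to $gV_v$ defines an
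equivariant map of graphs $f:\widehat\Theta\rightarrow T$.

\begin{lemma}\label{lem:marks}
  The map $f$ is an immersion.  A reduced path of length at least
  three whose image lies in a standard subtree runs along a face.
  Suppose that reduced paths $\gamma,\gamma'$ have the same image and
  that $\gamma$ does not run along a face.  Then there are vertices
  $y,y'$, within distance one of corresponding vertices of
  $\gamma,\gamma'$, that have the same image in $T$ and the same image
  in $\Theta$.
\end{lemma}

\begin{proof}
  The edges of $T$ at a vertex correspond to cosets $gA_u$ in $R$, and
  those in one standard subtree have a common element.  The edges at a
  lift of $x$ map to the cosets on a wheel of type $x$, and
  consecutive cosets correspond to corners.  By Lemma~\ref{lem:R}(b),
  $f$ is an immersion, and a turn maps into a standard subtree exactly
  when it is a corner.

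  Suppose that $\gamma$ has a turn that is not a corner.  Then the
  wheels for $\gamma$ and $\gamma'$ at this turn share two
  non-consecutive cosets.  If the wheels have the same type, take
  $y,y'$ to be the vertices at the turn.  Otherwise they meet in a
  path of length four, by Lemma~\ref{lem:R}(c).  Its middle coset
  gives neighbours $y,y'$ with the same image in $T$, and the letter
  read there is both $a_y^{\pm1}$ and $a_{y'}^{\pm1}$.  So $y$ and
  $y'$ have the same image in $\Theta$.

  Now suppose that every turn of $\gamma$, and hence of $\gamma'$, is
  a corner.  Each subpath of length three runs along a unique face,
  and maps into the standard subtree given by the frames of that face.
  If $\gamma$ does not run along a single face, then two successive
  such subpaths use twin corners at some vertex $y$.  Their frames
  differ by $a_y^{\pm1}$.  So the image of $\gamma$ lies in no
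  standard subtree, and it determines $a_y^{\pm1}$.  Take $y'$ to be
  the corresponding vertex of $\gamma'$.
\end{proof}

The group $V_v$ has $2\nu+2$ generators, two from each copy of $A$.
Assign to each such generator $s$ its own circuit $c_s\in\calc_v$,
based at $v$.  Let $G_0$ be the quotient of $\pi_1(\calg)$ by the
members of $\calc$ and the words $sc_s$.  If the axes of two
conjugates of these relators share a path of length $P$, then they
project to the same circuit, by Lemma~\ref{lem:code}(d).  Since paths
of length three have trivial stabilizers, the axes coincide, and each
relator generates the stabilizer of its axis.  Lemma~\ref{lem:tree}
gives a good action of $G_0$ on a space $X_0$, and a $C'(1/100)$
complex $\calx$ that is quasi-isometric to $X_0$.  By
Proposition~\ref{prop:step}(b), no non-identity element of $G_0$ fixes
two vertices of $\calx$ at distance more than two.

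For any quotient $G$ of $G_0$, let $\wt\Theta$ be the corresponding
quotient of $\widehat\Theta$.  Faces other than holes lift to closed
loops in $\wt\Theta$.  Hence so does every loop of length at most
$30m$ in $\Theta$.  We mark those geodesics of $\Theta$ that contain
no vertex of a hole.

\begin{proposition}\label{prop:tame}
  For $G=G_0$, the map $f:\wt\Theta\rightarrow X_0$ is $M_1$-tame,
  where $M_1$ does not depend on $n$ or $B$.
\end{proposition}

\begin{proof}
  We work in $\calx$.  Suppose that the image of a marked path runs
  along a 2-cell for more than $2P$ edges.  At least $P$ consecutive
  edges of this run lift to a standard subtree, and so follow a face,
  by Lemma~\ref{lem:marks}.  This face is not a hole.  By
  Lemma~\ref{lem:code}(d) the 2-cell comes from $\calc$.  So the whole
  run follows a face, and this face maps onto the 2-cell.  Since
  marked paths are geodesics, the run has length at most $m/2$.

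  Thus the image of a marked path is taut, and it bounds a ladder with
  any geodesic that has the same ends.  Every inner member of the
  ladder has an edge on the geodesic.  So a marked path whose ends
  have images at distance $d$ has length at most $m(d+2)$.  Marked
  paths therefore map to uniform quasigeodesics, which gives (T1) and
  (T2).

  For (T3) we may pass to subpaths, and assume that $\gamma,\gamma'$
  are very long marked paths whose corresponding ends have boundedly
  close images.  Take a shortest path $\beta$ from $f\gamma$ to the
  end of $f\gamma'$, and follow $f\gamma$ as far as $\beta$ and then
  $\beta$.  This path is taut.  For if it ran along more than $9m/10$
  edges of a 2-cell, then more than $4m/10$ of these would lie at the
  start of $\beta$, and the rest of the 2-cell would give a shorter
  route to $f\gamma$.  In the same way there is a taut path that goes
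  from the start of $f\gamma$ to $f\gamma'$ and then follows it.

  These two paths bound a ladder, and all but boundedly many of its
  members lie between $f\gamma$ and $f\gamma'$.  Each 2-cell in this
  middle part has at least $m/2-2P>2P$ edges on $f\gamma'$, and so is
  the image of a face along $\gamma'$.  As $f$ is an immersion, the
  middle part lifts to $\wt\Theta$, extending $\gamma'$.  Hence there
  is a path $\gamma''$ within $m$ of $\gamma'$ that has the same image
  as a subpath of $\gamma$ of length $10m$.

  Neither the first $m$ nor the last $m$ edges of this subpath run
  along a face.  Applying Lemma~\ref{lem:marks} to them gives vertices
  $y_1,y_2$ near $\gamma$, and vertices $g_1y_1,g_2y_2$ near
  $\gamma''$, where $g_i\in G_0$ fixes $f(y_i)$.  The paths that join
  these two pairs project to a loop of length less than $30m$ in
  $\Theta$, so $g_1=g_2$.  The points $f(y_1)$ and $f(y_2)$ are at
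  distance at least four, so $g_1=1$.  Thus $\gamma$ comes within
  $m+2$ of $\gamma'$.
\end{proof}

We can now define $\widehat G$.  In $\calg$, replace $A$ by a free
group of rank two, and replace $R$ by the free product of $\nu$ copies
of this free group.  Impose as relators the members of $\calc$, the
words $sc_s$, and the $n$th powers of all circuits.  This gives a
finite 2-complex $\calk\supseteq\Gamma$ that does not depend on $B$.
Put $\widehat G=\pi_1(\calk,o)$.  It maps onto every quotient of $G_0$
of exponent $n$.  Because of the relators $sc_s$ it is generated by
$\pi_1(\Gamma)$, and hence by circuits.  These have finite order, so
\emph{every element of $\widehat G$ is represented by a directed loop
in $\Gamma$}.

Choose a word in the generators of $A$ for each label.  The
words~\eqref{eq:octagon} are then null-homotopic in $\calk$.  So each
of our surfaces, with the interiors of its holes removed, maps to
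$\calk$.  Note that neither the relations of $A$ nor the relations
$w_x=1$ are needed for this.

\section{Two kinds of relation}\label{sec:seven}

Let $G$ be a quotient of $G_0$ with an $M$-good action on $X$.
Suppose given an equivariant map from the vertices of $\calx$ to $X$
that sends adjacent vertices to points at most $\lambda$ apart, and
let $x_0$ be the image of the base vertex.  Suppose that all but
finitely many sheets are designated as \emph{available}, and that
$f:\wt\Theta\rightarrow X$ is $M$-tame for the marked paths in these
sheets.

A pair $(H,Y)$, with $Y$ strongly quasiconvex and $H=\Stab(Y)$, will
be called a \emph{$(C,\Lambda)$-relation} if the following hold.  Each
non-identity element of $H$ has translation length at least $\Lambda$.
The overlap of $Y$ with any other translate of $Y$ is at most $C$.
Apart from those in finitely many sheets, which we say are
\emph{used}, marked paths in available sheets have overlap at most $C$
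with $Y$.

\begin{proposition}\label{prop:surface}
  There is $C=C(M,m)$ as follows.  Let $r$ be a directed loop at $o$
  of length $km$, with $k>60$ odd.  Suppose that $r=1$ in $G$ and that
  $\lambda(|r|+10m)\leq1$.  Then for every $\Lambda$ there is a
  $(C,\Lambda)$-relation $(H,Y)$ with the following property: if $K$
  is the kernel of the map from $\widehat G$ to a quotient of $G$ of
  exponent $n$ in which $H$ dies, then $r\in[K,K]$.
\end{proposition}

\begin{proof}
  Let $N$ be large.  By Proposition~\ref{prop:sheets} we can choose
  distinct available sheets for $r$ and $N$, each with a sign, so that
  the signed total number of holes is one.  Pair all but one of the
  holes with holes in sheets of the opposite sign, and identify the
  initial vertices of paired holes.  Let $Z$ be the component that
  contains the unpaired hole.  A loop in $Z$ shorter than $N$ meets at
  most one of the identified vertices, and so it is null-homotopic.

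  The frames at the initial corner of a hole identify the fibre of
  $\wt\Theta$ there with $G$, in such a way that $f(g)=gx_0$.  Use
  this to identify the fibres over paired vertices.  Since $r=1$ in
  $G$, we get a regular covering of the 2-complex $Z$ with group $G$.
  Let $H$ be the stabilizer of the component that contains the
  identity frame at the unpaired hole.  It is the image of $\pi_1(Z)$,
  and $f$ induces an equivariant map $F$ from the vertices of the
  universal cover $\wt Z$ to $X$.

  A geodesic of length at most $N/3$ in $\wt Z$ projects to a geodesic
  in $Z$, and meets at most one hole or pair of holes.  So it has the
  form $\gamma_1\beta\gamma_2$, where the $\gamma_i$ are marked or
  empty and $\beta$ has length at most $|r|+2$.  The image of $\beta$
  has diameter at most $1$.  If $\gamma_1$ and $\gamma_2$ had a long
  overlap, then so would subpaths of them lying more than $2m$ edges
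  from $\beta$.  By (T3) these would come within $2m$ of each other in
  $Z$, which is impossible for a geodesic.  Together with (T1), this
  bounds all Gromov products along the image of the geodesic by some
  $C_1$.

  By (T2) there is $N_0$, independent of $N$, such that each of these
  geodesics of length at least $N_0$ has span at least
  $20(C_1+\eps)$.  Take $N\geq6N_0$, cut an arbitrary geodesic of $\wt
  Z$ into portions of length $N_0$, and apply (H3).  We find that the
  Gromov products along its image are at most $C_2$, and that its span
  is at least its length divided by $N_0$, less $C_2$.  Hence the
  image of $F$ is $C_3$-quasiconvex.  Let $Y$ be its open
  $(C_3+\eps)$-neighbourhood.

  Each non-identity element of $\pi_1(Z)$ moves every point of the
  image of $F$ by at least $N/N_0-C_2$.  Projection to this invariant
  quasiconvex set increases displacements by a bounded amount.  So by
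  (H5) the element has translation length at least $\Lambda$, provided
  that $N$ is large.  In particular $Y$ is unbounded.

  Suppose that $Y$ and $gY$ have overlap more than $C$, where $C$ is
  large in terms of $M$ and $m$.  Then there are geodesics
  $\alpha,\alpha'$ of span about $C$ such that $F\alpha$ and
  $gF\alpha'$ follow the same segment.  For large $N$ they have length
  at most $N/3$.  After the portion $\beta$ has been deleted from
  each, there remain marked subpaths whose overlap is at least $C/4$.
  By (T3) these lie in the same component of $\wt\Theta$, so $g\in H$.
  This gives the bound for translates, and shows that $H=\Stab(Y)$.
  The same argument shows that a marked path that has overlap more
  than $C$ with $Y$ lies over a sheet of $Z$.

  Finally, take the surfaces of the sheets of $Z$, remove the
  interiors of their holes, and identify the initial corners of paired
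  holes.  The resulting connected complex maps to $\calk$, and the
  labels of its loops lie in $H$.  So it lifts to the cover of $\calk$
  with fundamental group $K$.  The boundaries of paired holes lift to
  the same loop, since they start at the same point and both read $r$.
  The signed sum of the surfaces is therefore a 2-chain in this cover
  whose boundary is a single lift of $r$, up to sign.  Hence
  $r\in[K,K]$.
\end{proof}

\begin{proposition}\label{prop:simple}
  There is $C=C(M,m)$ as follows.  Suppose that $\lambda m\leq1$, that
  $s,g\in G$ move $x_0$ by at most $1$, and that $g\neq1$.  Then for
  every $\Lambda$ there is a $(C,\Lambda)$-relation $(H,Y)$ such that
  $s$ lies in the normal closure of $g$ and $H$.
\end{proposition}

\begin{proof}
  By Proposition~\ref{prop:sheets} there are arbitrarily long marked
  paths.  Choose marked paths $\gamma_1,\ldots,\gamma_k$ over distinct
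  available sheets, with spans between $S$ and $2S$, where $k\geq3$
  and $S$ is large in terms of $M$ and $m$.  We may assume that the
  image of $\gamma_j$ starts within $1$ of $x_0$ and ends within $1$
  of $u_jx_0$, for some $u_j\in G$.  Put
  \[h=s\,(u_1gu_1^{-1})\cdots(u_kgu_k^{-1}).\]
  Reading the powers of $h$ gives a bi-infinite sequence of translates
  of the $\gamma_j$, two for each $j$ in turn, with gaps of size at
  most $3$ between their images.  Call any translate of any $\gamma_j$
  a leg.

  Two legs whose overlap exceeds some $C_1$ are equal.  Indeed, by
  (T3) they come within $2m$ of each other, so they lie over the same
  $\gamma_j$.  The path that joins them and a subpath of $\gamma_j$
  form a loop of length at most $4m$ in $\Theta$, and this lifts to a
  closed loop.  Consecutive legs in our sequence are distinct, since
  $g\neq1$.  So (H3) shows that $\|h\|\geq kS$ and that the sequence
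  stays boundedly close to $Y_h$.

  If $Y_h$ and $g'Y_h$ have overlap at least $20S$, then the two
  sequences have three consecutive legs in common.  The indices of a
  leg and of its two neighbours determine its position up to a power
  of $h$.  As $G$ acts freely on $\wt\Theta$, it follows that
  $g'\in\langle h\rangle$.  A marked path that has overlap at least
  $20S$ with $Y_h$ lies over one of the $k$ chosen sheets, by (T3).
  Take $(H,Y)=(\langle h\rangle,Y_h)$ with $k$ large.
\end{proof}

\section{Proof of the embedding theorem}\label{sec:eight}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:uniform}]
  The graph $\Gamma$, its circuits, and the constant
  $M=\max\{M_0,M_1,M(4),M(P)\}$ do not depend on $n$ or $B$.  Choose
  $L$ large in terms of $M$ and $m$.  Then choose $n_0\geq10\pi
  ML\sinh\rho$, so large that the group $A$ exists for all odd $n\geq
  n_0$.  Fix such an $n$ and a group $B$, and construct $G_0$ and
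  $X_0$ as in Section~\ref{sec:six}.  Initially every sheet is
  available.

  Make a list of tasks.  There is one for each directed loop $r$ at
  $o$ of length $km$ with $k>60$ odd, and one for each pair $(s,g)$ of
  elements of $G_0$.  Suppose that we have constructed $G_i$ and $X_i$
  satisfying the assumptions of Section~\ref{sec:seven} with
  $\lambda=L^{-i}$.  Take the first task, if there is one, that has
  not been done and that satisfies the hypotheses of
  Proposition~\ref{prop:surface} or Proposition~\ref{prop:simple} in
  $G_i$.  Let $(H,Y)$ be the resulting relation, with $\Lambda=10\pi
  L\sinh\rho$.  Add its translates to the family $\calb$, and declare
  the sheets that it uses to be no longer available.

  If $0<\|w\|\leq\eta L/1000$ then $w\notin H$, so $Y$ and $wY$ have
  overlap at most $C$.  Hence $Y$ and $Y_w$ have overlap at most
  $\|w\|+C_1$, which is less than $\eta L$.  With
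  Corollary~\ref{cor:burnside}, this shows that the enlarged family is
  $L$-admissible and that the quotient action of $G_{i+1}$ on
  $X_{i+1}$ is $M$-good.  The marked paths that remain have overlap at
  most $\eta L$ with every set in the family, by
  Lemma~\ref{lem:aperiodic} and the definition of a relation.  So
  Proposition~\ref{prop:survive} shows that the new map $f$ is
  $M$-tame, and the induction continues.

  Let $G$ be the direct limit.  It has exponent $n$, because
  translation lengths tend to zero.  By
  Proposition~\ref{prop:step}(b) it contains $V_o=A\times R$, and so
  it is infinite and contains $B$.  Any task whose hypotheses hold at
  all sufficiently late stages is eventually done.  This applies to
  each pair $(s,g)$ with $g\neq1$ in $G$, so $G$ is simple.

  Let $K$ be the kernel of $\widehat G\rightarrow G$.  Each element of
  $K$ is represented by a directed loop $r$.  By appending members of
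  $\calc$ we can arrange that its length is $km$ with $k>60$ odd.
  This loop is trivial in $G_i$ for all large $i$, so its task is
  eventually done, and $r\in[K,K]$.  Thus $K$ is perfect, and $G$ is
  of type $FP_2$.
\end{proof}

\section{Two applications}\label{sec:nine}

In both statements $n$ is a sufficiently large odd integer.  The first
is an analogue, in finite exponent and for type $FP_2$, of the
counting results of~\cite{ufp}.

\begin{corollary}
  There are continuum many isomorphism classes of simple groups of
  exponent $n$ and type $FP_2$.  Moreover, there is a closed
  4-manifold for which continuum many of these occur as the deck
  groups of connected regular covers with trivial first integral
  homology.
\end{corollary}

\begin{proof}
  There are continuum many finitely generated groups of exponent $n$.
  This is due to Atabekyan; see~\cite[\S2]{cg} for a short proof.  A
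  countable group contains only countably many of them.  So
  Theorem~\ref{thm:uniform} gives continuum many pairwise
  non-isomorphic simple quotients of $\widehat G$ of exponent $n$ with
  perfect kernel.  Take any closed 4-manifold with fundamental group
  $\widehat G$.
\end{proof}

In particular, a group of finite exponent and type $FP_2$ need not be
finitely presented, or even recursively presented.

\begin{corollary}
  There is a simple group of exponent $n$ and type $FP_2$ that does
  not embed coarsely in Hilbert space.
\end{corollary}

\begin{proof}
  Coulon and Gruber construct a finitely generated group of exponent
  $n$ that does not embed coarsely in Hilbert space~\cite{cg}.  Apply
  Theorem~\ref{thm:main} to it.  The inclusion of a finitely generated
  subgroup is a coarse embedding, so the larger group does not embed
  coarsely either.
\end{proof}

\end{document}
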